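# Masur–Veech volumes of all strata of quadratic differentials: a closed formula and the large genus asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the Masur–Veech volume of every stratum of quadratic differentials with at most simple poles. From it we prove the large genus volume conjecture of Aggarwal, Delecroix, Goujard, Zograf and Zorich for all strata. The proof allows many more poles than conjectured and gives a universal first correction term.

## 1. Introduction

Let $\mathbf d=(d_1,\dots,d_n)$ with $d_i\in\{-1,1,2,\dots\}$ and $\sum d_i=4g-4$. Let $\mathcal Q(\mathbf d)$ be the stratum of quadratic differentials that are not global squares and have labelled singularities of orders $d_i$. Its dimension is $D=2g-2+n$. In the normalization of [AEZ, ADGZZ],
$$\operatorname{Vol}\mathcal Q(\mathbf d)=2D\lim_{N\to\infty}N^{-D}\,\#\{\text{square-tiled surfaces in }\mathcal Q(\mathbf d)\text{ with at most }2N\text{ squares}\},$$
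where surfaces are weighted by $1/|\mathrm{Aut}|$.

Goujard and Möller [GM] point out that efficient volume formulas and large genus asymptotics are known for abelian differentials (see [CMZ, Ag1, CMSZ]) but are missing for quadratic differentials. Aggarwal, Delecroix, Goujard, Zograf and Zorich [ADGZZ, Conjecture 1] conjectured that
$$\operatorname{Vol}\mathcal Q(\mathbf d)\sim\frac4\pi\prod_i\frac{2^{d_i+2}}{d_i+2}\qquad(g\to\infty),$$
uniformly over all strata with at most $\log g$ poles. The best previous results are the following.

- Volumes are known in genus zero [AEZ], and in dimension at most 11 [Go] by the algorithm of [EO].
- For the principal strata (all $d_i=\pm1$) there are formulas and recursions [DGZZ, CMS, Ka, YZZ], and Aggarwal [Ag2] proved the large genus asymptotics.
- When all $d_i$ are odd, volumes are expressed through intersection numbers [CMS, DGY, MP].
- Rafi and Zorich [RZ] treat fixed genus with one large zero and many poles. In October 2026 they describe the large genus conjecture as wide open.

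**Theorem 1.** *Fix $\varepsilon>0$. Uniformly over all $\mathbf d$ with $n_-\le g^{1/2-\varepsilon}$ poles, as $g\to\infty$,*
$$\operatorname{Vol}\mathcal Q(\mathbf d)=\frac4\pi\prod_{i=1}^n\frac{2^{d_i+2}}{d_i+2}\left(1-\frac{\pi^2}{24D}+O_\varepsilon\Big(\frac{(1+n_-)^3}{D^2}\Big)\right).$$

Marking a regular point doubles the volume, so this proves the conjecture also when entries $d_i=0$ are allowed. We do not prove the companion conjecture $c_{\rm area}\to1/4$ of [ADGZZ].

### The closed formula

Put $\ell_i=1+d_i/2$, so that $\sum\ell_i=D$. Let $\mathcal E$ and $\mathcal O$ be the sets of indices with $d_i$ even and odd. Set
$$\mathcal V(\mathbf d)=\frac{(D-1)!}{2\cdot4^D}\prod_i(d_i+2)\cdot\operatorname{Vol}\mathcal Q(\mathbf d).$$
We use commuting variables $t_i$ with $t_i^2=0$, and write $t_I=\prod_{i\in I}t_i$ and $\ell_I=\sum_{i\in I}\ell_i$. Define
$$\sum_j\alpha_jy^j=\frac1{\cos(\pi y/2)},\qquad\sum_j\beta_jy^j=\frac{\pi y/2}{\sin(\pi y/2)}.$$
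Both sequences vanish for odd $j$. For even $j$ we have $\alpha_j=\frac4\pi(1-3^{-j-1}+5^{-j-1}-\cdots)$ and $0<\beta_j\le2^{1-j}$.

For a polynomial $U=\sum_{k\ge0}u_kz^k$ with nilpotent coefficients and $k\in\mathbb Z$, put
$$A_k(U)=\sum_{m\ge0}\frac1{m!}\sum_{k_1,\dots,k_m}u_{k_1}\cdots u_{k_m}\,\Gamma(K)\,\alpha_{K-m},\qquad K=k+k_1+\dots+k_m,\tag{1}$$
keeping only the terms with $K\ge\max(1,m)$. Define $B_k(U)$ in the same way with $\beta$ in place of $\alpha$. Write $(\cdot)_+$ for the part with nonnegative exponents. By nilpotency, iteration gives a unique solution $(\zeta,U)$ of
$$\zeta=z\exp\Big(-\sum_{k\ge2}B_k(U)z^{-k}\Big),\qquad U=\sum_{i\in\mathcal E}t_i(\zeta^{\ell_i})_+.\tag{2}$$
With $z=\xi^2$, write $\sum_{i\in\mathcal O}t_i\zeta^{\ell_i}=\sum_{\nu\text{ odd}}\theta_\nu\xi^\nu$, and let $\theta(\xi)=\sum_{\nu>0}\theta_\nu\xi^\nu$. Let $T$ act on polynomials of degree at most $D$ by
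$$T(z^j)=-\sum_{i\in\mathcal E}t_i\ell_i\Big(\zeta^{\ell_i}\sum_{k\ge1}\frac{\partial B_k}{\partial u_j}(U)\,z^{-k}\Big)_+.$$
Let $C_r=(-1)^{r-1}\sum_\sigma\prod_{v=1}^r\frac{2\xi_v}{\xi_v+\xi_{\sigma(v)}}$, summed over the $r$-cycles $\sigma$ of $\{1,\dots,r\}$ and expanded for $|\xi_1|>\dots>|\xi_r|$. Finally, put
$$\Phi^{\rm ev}=\frac14\Big(A_0+\sum_{k\ge1}kA_kA_{-k}\Big),$$
$$\Phi^{\rm odd}=\sum_{r\ge1}\frac4{8^r\,r!}\sum_{k_1,\dots,k_r\ge1}A_{k_1}\cdots A_{k_r}\,[\xi_1^{2k_1}\cdots\xi_r^{2k_r}]\;C_r\,e^{\theta(\xi_1)+\dots+\theta(\xi_r)}.$$

**Theorem 2.** *For every $\mathbf d$,*
$$\mathcal V(\mathbf d)=[t_1\cdots t_n]\Big(\Phi^{\rm ev}+\Phi^{\rm odd}-\frac14\log\det(1-T)+\frac12\sum_{\nu>0}\nu\,\theta_\nu\theta_{-\nu}\Big).$$

**Examples.** For $\mathcal Q(2,1,-1^3)$ we get $U=t_1(z^2-\pi^2/12)$, $A_1=\pi^2t_1/6$, $A_2=\pi^2/8$ and $A_3=7\pi^4t_1/24$. Then $\mathcal V=[t_1](A_3/2-A_1A_2/4)=9\pi^4/64$, so the volume is $\pi^4$, as computed in [GM]. The formula also gives the known values $0$, $10\pi^4/27$, $5\pi^4/9$ and $28\pi^4/135$ for $\mathcal Q(4)$, $\mathcal Q(8)$, $\mathcal Q(3,-1^3)$ and $\mathcal Q(5,-1)$.

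For $\mathcal Q(1^{996})$, the ratio of the conjectured value to the true volume is $1.000274$ [ADGZZ], while $1+\pi^2/(24D)\approx1.000275$.

The main step is the asymptotic solution of the Eskin–Okounkov pillowcase measure in an arbitrary polynomial external field (§3). It uses discrete Riemann–Hilbert problems [Bo], averages of ratios of characteristic polynomials [BS] and steepest descent [DZ]. As in [Ag1], the asymptotics come from a single dominant term.

## 2. Reduction to partitions

### 2.1. Pillowcase covers

Consider covers of the pillow $\mathbb C/(\mathbb Z[i]\rtimes\pm1)$ with the following ramification:

- profile $((2\ell_i)_{i\in\mathcal O},2,\dots,2)$ over one corner;
- profile $(2,\dots,2)$ over the other three corners;
- a single $\ell_i$-cycle over one further point for each $i\in\mathcal E$.

In period coordinates these covers form $2^{|\mathcal E|}$ translates of the lattice of square-tiled surfaces, and their degree is twice their area. The number of connected non-square covers of degree at most $N$, with labelled singularities, is asymptotic to $2^{|\mathcal E|}\operatorname{Vol}\mathcal Q(\mathbf d)\,(N/4)^D/(2D)$ [EO, Go].

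Let $f_\mu(\lambda)$ be the central characters of the symmetric groups and put $F_\ell=\ell f_{(\ell,1,\dots,1)}$. Let $w(\lambda)=(\dim\lambda/|\lambda|!)^2f_{(2,\dots,2)}(\lambda)^4$. By [EO], $w(\lambda)=0$ unless $\lambda$ is balanced (has empty 2-core). In that case $w(\lambda)=\prod k^{-2(-1)^k}$, where $k$ runs over the hook lengths.

For $I\subset\mathcal O$ of even size and $\nu=(2\ell_i)_{i\in I}$, put $G_I=\mathfrak z(\nu)f_{(\nu,2,\dots,2)}/f_{(2,\dots,2)}$, where $\mathfrak z$ is the order of the centralizer. Put $G_I=0$ for $|I|$ odd. Let
$$Z=\Big\langle e^{\sum_{\mathcal E}t_ih^{\ell_i}F_{\ell_i}}\sum_{I\subset\mathcal O}t_Ih^{\ell_I}G_I\Big\rangle,\qquad Z^{\rm ab}=\Big\langle e^{2\sum_{\mathcal E}t_ih^{\ell_i}F_{\ell_i}}\Big\rangle'.$$
These are normalized averages over partitions, with weights $w(\lambda)e^{-h|\lambda|}$ and $e^{-2h|\lambda|}$ respectively.

By the Frobenius formula, $\log Z$ counts connected covers. The global squares among them are the covers that factor through the torus. Each has two lifts, and each extra branch point has two preimages, so they contribute $\frac12\log Z^{\rm ab}$. Hence
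$$\mathcal V(\mathbf d)=\lim_{h\to0}\,[t_1\cdots t_n]\big(\log Z-\tfrac12\log Z^{\rm ab}\big).\tag{3}$$

### 2.2. Maya diagrams

Let $\mathbb Z'=\mathbb Z+\frac12$. A Maya diagram is a set $S\subset\mathbb Z'$ such that $S^*=S\,\triangle\,\mathbb Z'_{<0}$ is finite. Put $\epsilon(x)=(-1)^{x+1/2}$, $c(x)=\epsilon(x)\operatorname{sgn}x$, and
$$p_k=\sum_{x\in S^*}\operatorname{sgn}(x)x^k,\qquad\bar p_k=\sum_{x\in S^*}c(x)x^k,\qquad r(z)=\prod_{x\in S^*}(z-x)^{c(x)}.$$
Then $S=\{\lambda_i-i+\frac12+p_0\}$ for a unique partition $\lambda$, and $p_1=|\lambda|+p_0^2/2$. Call $S$ balanced if $\bar p_0=0$. This means that $\lambda$ is balanced and $p_0$ is even.

We may therefore compute $\langle\cdot\rangle$ over balanced diagrams with weight $we^{-hp_1}$, and $\langle\cdot\rangle'$ over all diagrams with weight $e^{-2hp_1}$. In both cases $p_0$ is symmetric and independent of $\lambda$.

Hooks are the pairs $y<x$ with $x\in S$ and $y\notin S$. Substituting $1_S=1_{x<0}+\operatorname{sgn}\cdot1_{S^*}$ in $\log w$ gives
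$$w=\prod_{x\in S^*}\gamma(x)\prod_{\substack{x,y\in S^*\\y<x}}(x-y)^{2c(x)c(y)},\qquad\gamma(x)=\prod_{1\le j<|x|}j^{-2(-1)^j}.\tag{4}$$

Let $\rho(z)=\sqrt2\,\Gamma(\frac z2+\frac34)/\Gamma(\frac z2+\frac14)\sim z^{1/2}$. It has order $\epsilon(x)$ at each $x\in\mathbb Z'_{<0}$ and no other zeros or poles. Induction using $\rho(z)\rho(z+1)=z+\frac12$, and the reflection formula, give respectively
$$\gamma(x)=\tfrac2\pi\,\rho(|x|)^{2c(x)},\qquad\rho(z)=\rho(-z)\tan\pi(\tfrac z2+\tfrac14).\tag{5}$$

### 2.3. Top weight of the characters

Give $z$, $p_k$ and $\bar p_k$ the weights $1$, $k+1$ and $k$. Put
$$\zeta_p(z)=z\exp\Big(-\sum_{k\ge0}p_kz^{-k-1}\Big),\qquad R(z)=z^{1/2}r(z).$$
For balanced $S$ we have $r=\exp(-\sum_{k\ge1}\bar p_kz^{-k}/k)$. Write $\operatorname{Res}$ for the coefficient of $\prod z_i^{-1}$ in the expansion for $1\ll|z_1|\ll|z_2|\ll\cdots$.

**Lemma 3.** *We have $F_\ell=-\frac1\ell[z^{-1}]\zeta_p^\ell$ plus a polynomial in the $p_k$ of weight at most $\ell-1$. On balanced diagrams, $G_I$ equals*
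$$G_I^{\rm top}=\operatorname{Res}\,\prod_{i\in I}\zeta_p(z_i)^{\ell_i}\sum_{\substack{I=J\sqcup J'\\|J|=|J'|}}\det\Big[\frac1{z_a-z_b}\Big]\det\Big[\frac{R(z_a)}{R(z_b)(z_a-z_b)}\Big]\tag{6}$$
*plus a polynomial in the $p_k,\bar p_k$ of weight less than $\ell_I$. Here $a\in J$ and $b\in J'$.*

*Proof.* Frobenius's formula [Mac, I.7, Example 7] states that
$$F_\ell=-\frac1\ell[z^{-1}]\prod_{j=0}^{\ell-1}\Big(z+\frac{\ell-1}2-j\Big)\prod_{x\in S^*}\Big(\frac{z-x-\ell/2}{z-x+\ell/2}\Big)^{\operatorname{sgn}x}.$$
The logarithm of the product is $\ell\log\zeta_p$ plus terms of weight at most $-2$. This proves the first claim.

For the second, let $I=\{1,\dots,m\}$ and take $N$ large and even. Let $x_1,\dots,x_{2M}$ be the elements of $S$ above $-N$, and put $y=x+N-\frac12$. Let $\mathsf h_k=1/k!!$ for even $k\ge0$ and $\mathsf h_k=0$ otherwise. Put $\mathsf s=\det[\mathsf h_{y_a-j+1}]_{a,j=1}^{2M}$. By the Jacobi–Trudi formula,
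$$G_I=(\mathsf D_{\nu_1}\cdots\mathsf D_{\nu_m}\mathsf s)/\mathsf s,$$
where $\mathsf D_\nu$ is the sum of the $2M$ shifts $x_a\mapsto x_a-\nu$.

The determinant $\mathsf s$ vanishes unless each sign $\epsilon(x_a)$ occurs $M$ times. In that case it splits into two Vandermonde determinants. Up to a constant sign it equals
$$\Pi=\prod_{a<a'}\delta(x_a,x_{a'})\prod_ab(x_a)^{-1}.$$
Here $\delta(x,x')=x-x'$ if $\epsilon(x)=\epsilon(x')$, and $\delta(x,x')=\epsilon(x)$ otherwise. Also $b(x)=(2\lfloor y/2\rfloor)!!$, with $1/b=0$ for $y<0$. We use $\Pi$ also for the intermediate configurations.

Suppose the $i$-th shift moves a point $x$ with $\epsilon(x)=\epsilon_i$. It multiplies $\Pi$ by $\epsilon_i(-1)^{M+i}$ times the residue at $z=x$ of
$$Q_i(z)=\frac{b(z)}{b(z-\nu_i)}\cdot\frac{\prod_{\epsilon(x_a)=-\epsilon_i}(z-\nu_i-x_a)}{\prod_{\epsilon(x_a)=\epsilon_i}(z-x_a)}.$$
Here the $x_a$ are the current positions, and the first factor is a polynomial on each parity class. Only sequences with $\sum\epsilon_i=0$ contribute, and for these the product of the signs is $1$.

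For the initial positions, cancellation shows that $Q_i$ is a fixed monic polynomial of degree $(\nu_i-\epsilon_i)/2$ times
$$r(z)^{-\epsilon_i}\prod_{x\in S^*,\ \epsilon(x)=-\epsilon_i}\Big(1-\frac{\nu_i}{z-x}\Big)^{\operatorname{sgn}x}.$$
So the top weight part of $Q_i$ is $R^{-\epsilon_i}\zeta_p^{\nu_i/2}$. An earlier shift at $z_i$ multiplies $Q_j(z_j)$ by
$$(z_j-z_i)(z_j-z_i+\nu_i-\nu_j)\ \text{ if }\epsilon_i=\epsilon_j,\qquad\frac1{(z_j-z_i+\nu_i)(z_j-z_i-\nu_j)}\ \text{ otherwise}.$$
The top weight part of this factor is $(z_j-z_i)^{2\epsilon_i\epsilon_j}$.

Summing over the last shifted point extracts the coefficient of $z_m^{-1}$ at infinity. The result is polynomial in the earlier points, so the same applies to $z_{m-1}$, and so on. Cauchy's determinant formula now gives (6). ∎

## 3. The pillowcase measure in an external field

In this section $U=\sum u_ks^k$ is any polynomial with nilpotent coefficients. All limits and bounds are coefficientwise in the nilpotent parameters. Put
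$$\phi(s)=s-U(s),\qquad d\mu=\frac{\phi'(s)\,ds}{\pi\cosh\phi(s)},\qquad\Lambda(s)=\frac12\int\log(s-s')\,d\mu(s')\quad(s\notin\mathbb R).$$
The upper and lower boundary values of $\Lambda$ are $\Lambda_0\pm i\arctan e^{-\phi}$, where $\Lambda_0(s)=\frac12\int\log|s-s'|\,d\mu(s')$.

### 3.1. Moments

The measures $d\mu_0=ds/(\pi\cosh s)$ and $ds/(2\cosh^2s)$ have moments $j!\alpha_j$ and $j!\beta_j$. The inverse $\psi$ of $\phi$ is a polynomial, and Lagrange's formula reads
$$H(\psi(s))=H(s)+\sum_{m\ge1}\frac1{m!}\partial_s^{m-1}(U^mH').$$
Substituting $\psi$ in an integral is legitimate, since it amounts to finitely many integrations by parts. Taking $H=s^k/k$ with $k\ge1$ gives
$$\int s^kd\mu=kA_k,\qquad\int s^{k-1}\Big(\frac1{1+e^{2\phi}}-1_{s<0}\Big)ds=B_k.\tag{7}$$
So $\Lambda$ has the expansion $\frac12\log s-\frac12\sum_{k\ge1}A_ks^{-k}$ at infinity. We also have
$$\Phi^{\rm ev}(U)=\frac14\iint\log\frac{\psi(s)-\psi(s')}{s-s'}\,d\mu_0(s)\,d\mu_0(s').\tag{8}$$
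Indeed, the integrand is a polynomial in $s,s'$, equal to
$$\log\frac{\psi(s)}s-\sum_{k\ge1}\frac1k\Big(\frac{\psi(s')^k}{\psi(s)^k}-\frac{s'^k}{s^k}\Big).$$
Apply Lagrange's formula to each factor and discard the negative powers of $s$, which cancel in total.

Differentiate (8) and put $v=s^k/\phi'$. This gives
$$\frac{\partial\Phi^{\rm ev}}{\partial u_k}=\frac14\iint\frac{v(s)-v(s')}{s-s'}\,d\mu\,d\mu=\int\frac{s^k\Lambda_0'(s)}{\pi\cosh\phi}\,ds.\tag{9}$$

### 3.2. The scaling limit

Give a balanced diagram the weight $w\exp(-hp_1+\sum u_kh^kp_k)$. Let $Z_U$ be the total weight, and $\mathbb E_U$, $\mathbb P_U$ the normalized expectation and probability. Put $\hat R(z)=z^{1/2}r(z/h)$. Define $\mathcal F$ by $\mathcal F(0)=0$ and $\partial\mathcal F/\partial u_k=B_{k+1}$.

**Proposition 4.** *As $h\to0$:*

*(a) $\log(Z_U/Z_0)=h^{-1}\mathcal F(U)+\Phi^{\rm ev}(U)+o(1)$.*

*(b) Coefficientwise in the expansions at infinity,*
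$$\mathbb E_U\det\Big[\frac{\hat R(z_a)}{\hat R(z'_b)(z_a-z'_b)}\Big]\to\det\Big[\frac{\cosh(\Lambda(z_a)-\Lambda(z'_b))}{z_a-z'_b}+\frac12e^{-\Lambda(z_a)-\Lambda(z'_b)}\Big].$$
*In particular, the expectation of every polynomial in the $h^k\bar p_k$ converges.*

*Proof.* **Step 1: exact identities.** Put $\omega(x)=\gamma(x)e^{-\operatorname{sgn}(x)\phi(hx)}$. Let $L(x,y)=\sqrt{\omega(x)\omega(y)}/(x-y)$ if $c(x)\ne c(y)$, and $L(x,y)=0$ otherwise. The operator $L$ on $\ell^2(\mathbb Z')$ is antisymmetric and of trace class. By (4) and Cauchy's formula, the weight of $S$ is the principal minor $\det L_{S^*}$. This minor vanishes if $S$ is not balanced.

Let $(\mathbf e_x,\mathbf e'_x)$ be the standard basis $(\mathbf e_1,\mathbf e_2)$ if $c(x)=1$, and $(\mathbf e_2,\mathbf e_1)$ if $c(x)=-1$. Define
$$\mathbf f=(1-L)^{-1}(\sqrt\omega\,\mathbf e),\qquad P(z)=1+\sum_x\frac{\sqrt{\omega(x)}\,\mathbf f(x)\,\mathbf e_x'^{\,\top}}{z-x}.$$
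Then $\sqrt{\omega(x)}P(x)\mathbf e_x=\mathbf f(x)$, so
$$\operatorname*{res}_{z=x}P(z)\mathbf e'_x=\omega(x)P(x)\mathbf e_x.\tag{10}$$

Suppose first that $\omega$ is truncated to a finite set. By (10), $\det P$ has no poles, so $\det P=1$. Border $L$ with rows $z_a$ and columns $z'_b$, treating these as points with $\omega=1$ and with $c=1$ and $c=-1$ respectively. By Cauchy's formula, the bordered minor on $S^*$ is $\det L_{S^*}$ times the determinant on the left below. Summing over $S^*$ and taking a Schur complement gives
$$\mathbb E_U\det\Big[\frac{r(z_a)}{r(z'_b)(z_a-z'_b)}\Big]=\det[\mathcal K(z_a,z'_b)],\tag{11}$$
where
$$\mathcal K(z,z')=\frac1{z-z'}+\sum_{c(x)=-1,\ c(y)=1}\frac{\sqrt{\omega(x)\omega(y)}\,(1-L)^{-1}_{xy}}{(z-x)(y-z')}.$$

Repeat the construction of $P$ with the row vector $\mathbf e_1^\top/(z-z')$ in place of the identity matrix. This gives a row vector satisfying (10) whose first entry is $\mathcal K(z,z')$. Its product with $P(z)^{-1}$ has a pole only at $z'$ and vanishes at infinity. Hence
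$$\mathcal K(z,z')=\frac{(P(z')^{-1}P(z))_{11}}{z-z'}.\tag{12}$$
It follows that $\mathbb E_U(r'/r)=(P^{-1}P')_{11}$, and so
$$c(x)\,\mathbb P_U(x\in S^*)=\operatorname*{res}_{z=x}(P^{-1}P')_{11}.\tag{13}$$
Since $\omega$ decays exponentially, we may remove the truncation in $\det P=1$, in (13), and in the expansions of (11) and (12) at infinity.

For $U=0$ the operator $L$ is real antisymmetric, so $\|(1-L)^{-1}\|\le1$. The nilpotent part of $L$ and the vector $\sqrt\omega$ have norms $O(h^{-C})$. Therefore
$$P(z)=O(h^{-C})\quad\text{when }\operatorname{dist}(z,\mathbb Z')\ge1/4.\tag{14}$$

**Step 2: removing the poles.** Let $\sigma_1,\sigma_3$ be the Pauli matrices. Put $\tau=\tan\pi(\frac s{2h}+\frac14)$ and
$$M(s)=h^{\sigma_3/2}P(s/h)\,\rho(s/h)^{\sigma_3},\qquad N(s)=\begin{pmatrix}1&e^{-\phi}/\tau\\-e^{-\phi}\tau&1\end{pmatrix}.$$
By (5), condition (10) takes the same form for $x>0$ and $x<0$. If $\epsilon(x)=1$, the first column of $M$ is regular at $s=hx$, and the second has residue $\frac{2h}\pi e^{-\phi}$ times the first. If $\epsilon(x)=-1$, the same holds with the columns exchanged.

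The matrix $N$ satisfies these conditions too, and $\det N=1+e^{-2\phi}$. Hence $\Xi=MN^{-1}$ is holomorphic in
$$\Omega=\{s:|\operatorname{Im}s|<1+|\operatorname{Re}s|\}.$$
Put $\mathcal J=\Xi^{-1}\Xi'$. By (13), the $(1,1)$ entry of $M^{-1}M'=N^{-1}\mathcal JN+N^{-1}N'$ has residue $\epsilon(x)\mathbb P_U(x\in S)$ at $s=hx$. Computing this residue gives
$$\mathbb P_U(x\in S)=\frac1{1+e^{2\phi}}-\frac h{\pi\cosh\phi}\cdot\begin{cases}\mathcal J_{21}&\text{if }\epsilon(x)=1,\\\mathcal J_{12}&\text{if }\epsilon(x)=-1,\end{cases}\tag{15}$$
with the right side evaluated at $s=hx$.

**Step 3: an explicit approximation.** For $\pm\operatorname{Im}s\ge1$ we have $\tau=\pm i+O(e^{-\pi|\operatorname{Im}s|/h})$. Replacing $\tau$ by $\pm i$ turns $N$ into
$$N_\pm=(1+e^{-2\phi})^{1/2}\exp(\mp i\arctan(e^{-\phi})\,\sigma_1).$$
Define
$$M^0(s)=\begin{pmatrix}1&\frac{s-A_1}2\\0&1\end{pmatrix}\begin{pmatrix}\frac12&-\frac12\\1&1\end{pmatrix}e^{-\Lambda(s)\sigma_1}.$$
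By the boundary values of $\Lambda$, the functions $M^0N_\pm^{-1}$ in the two half-planes glue to a holomorphic function $\Xi^0$ on $\Omega$. Since $e^{2\Lambda}=s-A_1+O(1/s)$, we have $M^0s^{-\sigma_3/2}=1+O(1/s)$ outside $\Omega$. Direct calculation gives
$$\operatorname{tr}\big(\sigma_1(\Xi^0)^{-1}(\Xi^0)'\big)=-2\Lambda_0',\tag{16}$$
$$\big(M^0(s')^{-1}M^0(s)\big)_{11}=\cosh(\Lambda(s)-\Lambda(s'))+\frac{s-s'}2e^{-\Lambda(s)-\Lambda(s')}.\tag{17}$$

**Step 4: comparison.** Let $Y=\Xi(\Xi^0)^{-1}$ in $\Omega$ and $Y=M(M^0)^{-1}$ outside $\Omega$. Outside $\Omega$, $Y$ tends to $1$ at infinity. In $\Omega$ it grows at most polynomially. This is clear away from $h\mathbb Z'$, and follows near $h\mathbb Z'$ from the maximum principle.

By (14), the jump of $Y$ across $\partial\Omega$ is
$$MN^{-1}(N-N_\pm)(M^0)^{-1}=O\big(h^{-C}|s|^Ce^{-\pi|\operatorname{Im}s|/h}\big).$$
By Liouville's theorem, $Y-1$ is the Cauchy integral of this jump. So $Y-1$ and $Y'$ are $O(e^{-1/h})$ uniformly on $\mathbb R$. Each coefficient of the expansion of $Y-1$ at $i\infty$ is also $O(e^{-1/h})$.

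The expansion of $h^{1/2}\rho(s/h)$ tends to $s^{1/2}$ coefficientwise. Thus (11), (12) and (17) give (b). For its last assertion, divide by the Cauchy determinant and note that the coefficients of the products $\prod_ar(z_a)$ span the polynomials in the $\bar p_k$.

For (a), insert (15) into
$$\partial_{u_k}\log Z_U=\sum_x(hx)^k\big(\mathbb P_U(x\in S)-1_{x<0}\big).$$
By the midpoint rule and (7), the first term of (15) contributes $h^{-1}B_{k+1}+O(h)$. The second term gives two Riemann sums of mesh $2h$. By (16) their sum tends to the integral in (9). Taking the $u_k$ generic and integrating proves (a). ∎

## 4. Proof of Theorem 2

### 4.1. Even zeros

We use the formal stationary phase expansion. Let $f(p)$ and $q(p)$ be polynomials, with $f$ nilpotent, and let $y(u)$ be a power series. Let $(p^*,u^*)$ solve $p=\mathcal F'(u)$, $u=f'(p)$. Put $\mathcal C=f(p^*)+\mathcal F(u^*)-u^*\cdot p^*$. Then
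$$e^{-\mathcal C/h}\,q(h\partial_u)\,e^{f(h\partial_u)/h}\big(y\,e^{\mathcal F/h}\big)\Big|_{u=0}=\frac{q(p^*)\,y(u^*)}{\sqrt{\det(1-f''(p^*)\mathcal F''(u^*))}}+O(h).\tag{18}$$
Indeed, the Leibniz rule expands the derivative into bipartite graphs. A component with only $f$- and $\mathcal F$-vertices and $b$ loops has order $h^{b-1}$. The trees sum to $\mathcal C/h$ and the one-loop graphs give the determinant. The trees rooted at $q$ and $y$ give $q(p^*)$ and $y(u^*)$.

The left side of (18) is polynomial in $h$ and linear in finitely many coefficients of $y$. So the limit is unchanged if $q$ and $y$ depend on $h$ and converge, with $q$ of bounded degree.

Put $\hat p_k=h^{k+1}p_k$ for $0\le k\le D$, and $f(p)=-\sum_{\mathcal E}\frac{t_i}{\ell_i}[z^{-1}]\zeta_p^{\ell_i}$. By Lemma 3, the exponent in $Z$ is $f(\hat p)/h+O(h)$. Multiplication by $\hat p_k$ acts as $h\partial_{u_k}$ on averages containing $e^{u\cdot\hat p/h}$. Proposition 4 therefore lets us apply (18).

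Since $\partial f/\partial p_k=\sum_{\mathcal E}t_i[z^k]\zeta_p^{\ell_i}$, the critical point satisfies
$$p_k^*=B_{k+1}(U),\qquad U=\sum_{\mathcal E}t_i(\zeta_{p^*}^{\ell_i})_+,\qquad f''\mathcal F''=T.$$
The average of $p_0$ times any function of $\lambda$ vanishes, so (18) with an extra factor $\hat p_0$ shows that $p_0^*=0$. Thus $(\zeta_{p^*},U)$ is the solution of (2), and
$$e^{-\mathcal C/h}Z\to\det(1-T)^{-1/2}\,e^{\Phi^{\rm ev}}\,\mathcal G,\qquad\mathcal G=\sum_{I\subset\mathcal O}t_I\mathcal G_I.$$
Here $\mathcal G_I$ is (6) with $\zeta_p$ replaced by $\zeta$ and with the second determinant replaced by the limit in Proposition 4(b).

For $\langle\cdot\rangle'$ the sites are independent, and (7) gives $\log\langle e^{2u\cdot\hat p/h}\rangle'=2\mathcal F/h+O(h)$. Applying (18) with $h/2$ in place of $h$ gives $e^{-2\mathcal C/h}Z^{\rm ab}\to\det(1-T)^{-1/2}$. By (3), it remains to show that
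$$\log\mathcal G=\Phi^{\rm odd}+\frac12\sum_{\nu>0}\nu\,\theta_\nu\theta_{-\nu}.\tag{19}$$

### 4.2. The series $\mathcal G$ is a fourth power

The kernel in Proposition 4(b) is an antisymmetric kernel plus a symmetric kernel of rank one. The determinant is affine in the rank one part, and exchanging $J$ and $J'$ reverses the sign of that contribution. So we may drop the rank one part.

Expand the two determinants into cycles. Taking the logarithm keeps the single cycles. For $|I|=m$ even, we get
$$[t_I]\log\mathcal G=-\operatorname{Res}\,\prod_{i\in I}\zeta(z_i)^{\ell_i}\sum_{\sigma=(i_1\cdots i_m)}\frac{\operatorname{tr}(\operatorname{ad}X_{i_1}\cdots\operatorname{ad}X_{i_m})}{\prod_i(z_i-z_{\sigma(i)})},\tag{20}$$
where $[t_I]$ refers to the variables indexed by $\mathcal O$, and
$$X_i=\frac12\begin{pmatrix}0&e^{\Lambda(z_i)}\\e^{-\Lambda(z_i)}&0\end{pmatrix}\in\mathfrak{sl}_2.$$
Here we used $[X_i,[X_j,\sigma_3]]=\cosh(\Lambda(z_i)-\Lambda(z_j))\sigma_3$. It shows that the trace is the sum of the two alternating products of $\cosh$ factors around the cycle.

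We claim that the sum over $m$-cycles
$$\mathcal L_m=\sum_\sigma\frac{X_{\sigma(m)}X_{\sigma^2(m)}\cdots X_{\sigma^{m-1}(m)}}{\prod_i(z_i-z_{\sigma(i)})}$$
is a Lie polynomial in free variables $X_1,\dots,X_{m-1}$. This is a form of the Kleiss–Kuijf relations [KK]. It is clear for $m=2$. For $m\ge3$, as a function of $z_1$, $\mathcal L_m$ has simple poles and is $O(z_1^{-2})$ at infinity. Its residue at $z_j$, for $1<j<m$, is $\mathcal L_{m-1}$ with $X_j$ replaced by $[X_1,X_j]$. Its residue at $z_m$ is minus the sum of the others. The claim follows by induction.

The Killing form of $\mathfrak{sl}_2$ is four times the trace form. By the claim, we may replace the trace in (20) by $4\operatorname{tr}(X_{i_1}\cdots X_{i_m})$. Comparing with the cycle expansion of (6), we obtain
$$\mathcal G=(\mathcal G^0)^4,\qquad\mathcal G^0=\sum_I2^{-|I|}\,t_I\,G_I^{\rm top}\Big|_{\zeta_p=\zeta,\ R=e^\Lambda}.$$

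### 4.3. Evaluation of $\mathcal G^0$

Consider the basic representation of $\widehat{\mathfrak{sl}}_2$, with $[E_a^+,E_b^-]=H_{a+b}+a\delta_{a+b,0}$ and $E^\pm(z)=\sum E_k^\pm z^{-k-1}$. Then $[H_k,E^\pm(z)]=\pm2z^kE^\pm(z)$. By the Frenkel–Kac construction [FK], the vacuum expectation of $\prod E^{\epsilon_i}(z_i)$ is $\prod_{i<j}(z_i-z_j)^{2\epsilon_i\epsilon_j}$ if $\sum\epsilon_i=0$, and zero otherwise.

For odd $\nu$ put $J_\nu=E^+_{(\nu+1)/2}+E^-_{(\nu-1)/2}$. Then $[J_\nu,J_{\nu'}]=\nu\delta_{\nu+\nu',0}$. The operators obtained from the series $\zeta^{\ell_i}$ by $\xi^\nu\mapsto J_\nu$ commute, because $\zeta^{\ell_i}d\zeta^{\ell_j}$ has no residue. Hence (6) says that
$$\mathcal G^0=\langle0|\,e^{\frac12\sum_\nu\theta_\nu J_\nu}\,e^{\mathsf b}\,|0\rangle=e^{\frac18\sum_{\nu>0}\nu\theta_\nu\theta_{-\nu}}\,\langle0|\,e^{\frac12\sum_{\nu>0}\theta_\nu J_\nu}\,e^{\mathsf b}\,|0\rangle,$$
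where $\mathsf b=\frac14\sum_{k\ge1}A_kH_{-k}$. Now let
$$V(\xi)=1+2\sum_kH_k\xi^{-2k}+2\sum_{\nu\text{ odd}}\big(E^-_{(\nu-1)/2}-E^+_{(\nu+1)/2}\big)\xi^{-\nu}.$$
It satisfies $[J_\nu,V(\xi)]=2\xi^\nu V(\xi)$ and $\langle0|V|0\rangle=1$. By Lepowsky–Wilson [LW], the representation is irreducible under the $J_\nu$. So $V$ is the vertex operator $\exp(2\sum_{\nu>0}J_{-\nu}\xi^\nu/\nu)\exp(-2\sum_{\nu>0}J_\nu\xi^{-\nu}/\nu)$, and
$$\langle0|e^{\frac12\sum_{\nu>0}\theta_\nu J_\nu}V(\xi_1)\cdots V(\xi_r)|0\rangle=e^{\sum\theta(\xi_v)}\prod_{u<v}\Big(\frac{\xi_u-\xi_v}{\xi_u+\xi_v}\Big)^2.$$
The last product equals $\det[2\xi_u/(\xi_u+\xi_v)]$, whose connected part is $C_r$. Since $\mathsf b=\frac18\sum A_k[\xi^{2k}]V(\xi)$, taking logarithms gives (19). This proves Theorem 2. ∎

The operators $H_{-k}$ with $k\ge1$ commute. Hence each coefficient $[\prod\xi_v^{2k_v}]C_re^{\sum\theta(\xi_v)}$ may be computed with any ordering of the $|\xi_v|$.

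## 5. Proof of Theorem 1

We may assume $\varepsilon\le1/3$. Then $D$ is large and $n_-\le D^{1/2-\varepsilon}$. Constants depend only on $\varepsilon$. Put $\Delta=D/3$, so that $\Delta^D/\Gamma(D)$ is exponentially small.

### 5.1. The implicit equation is a small perturbation

Call $\ell_I-k$ the *defect* of the monomial $t_Iz^k$. All series below have nonnegative defects. Let $\|\cdot\|$ be the sum of $|\text{coefficient}|\cdot\Delta^{-\text{defect}}$ over the monomials of defect at most $D$. This seminorm is submultiplicative. Write
$$U+\theta=\sum_{i=1}^nt_iz^{\ell_i}+W.$$

**Lemma 5.** *We have $\|W+\beta_2\sum_{\ell_i\ge2}\ell_it_iz^{\ell_i-2}\|=O(D^{-2})$, and in particular $\|W\|=O(1/D)$. The last two terms in Theorem 2 contribute $O(D\Delta^D)$.*

*Proof.* For $2\le K\le D$ put $x=K/D$ and
$$\kappa_K=\Gamma(K)(2\Delta)^{-K}\sum_{I\subset\mathcal E,\ 2|I|<K}2^{|I|}.$$
Since $|\mathcal E|\le D/2$, the sum is at most $(1+2x)^{D/2}x^{-(K-1)/2}$. The function $x(1+2x)^{1/x}$ is increasing on $(0,1]$ and is at most $\min(3,e^2x)$. With $\Gamma(K)\le e(K/e)^K$, this gives
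$$\kappa_K\le e\sqrt x\,\min\big(0.96,\tfrac32\sqrt x\big)^K.$$
Treating $K\le4$ directly, we get $\kappa_2+\kappa_3=O(D^{-2})$ and $\sum_{K\ge4}\kappa_K=O(D^{-3})$.

Expand $B=\sum_{k\ge2}B_k(U)z^{-k}$ by (1). Consider a term that uses $t_iz^{\ell_i}$ for $i\in I$, and $j$ monomials of $W$. Its numerical factor is at most $\Gamma(K)2^{1-K+|I|+j}/j!$, where $K>2|I|$. Its defect is $K$ plus the defects of the $j$ monomials. So the terms with a given $K$ have total norm at most $2e^{2\|W\|}\kappa_K$.

If $\|W\|\le1$, it follows that $\|B\|=O(D^{-2})$ and
$$\Big\|\sum_it_i(\zeta^{\ell_i}-z^{\ell_i})\Big\|\le\sum_i(e^{\ell_i\|B\|}-1)=O(1/D).$$
These bounds therefore persist when (2) is solved by iteration from $W=0$.

The terms of $B$ with $j\ge1$ or $K\ge4$ now have norm $O(D^{-3})$. The others sum to $\beta_2z^{-2}$. Expanding $\zeta^\ell=z^\ell e^{-\ell B}$ proves the first claim. The same bounds give $\|\sum\nu\theta_\nu\theta_{-\nu}\|=O(D)$.

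For $T$, measure the entry $T_{j'j}$ by $\|T_{j'j}z^{j'-j}\|$ and use the maximal column sum as the norm. As above, the terms of $\sum_k\partial_{u_j}B_k\,z^{-k-j}$ with $K\ge2$ have norm $O(D^{-2})$. The only term with $K=1$ is $z^{-1}$, for $j=0$.

Hence $T=T'+T''$, where $\|T'\|=O(1/D)$, $T''(1)=-\sum_{\mathcal E}t_i\ell_iz^{\ell_i-1}$, and $T''(z^j)=0$ for $j>0$. We have $\|T''\|\le3$ and $T''^2=0$. Thus $\|T^2\|=O(1/D)$, and $\|\log\det(1-T)\|\le(D+1)\sum_{m\ge1}\|T^m\|=O(D)$. Finally, $t_1\cdots t_n$ has defect $D$. ∎

### 5.2. Taylor coefficients

Let $\Phi=\Phi^{\rm ev}$ if $\mathcal O=\emptyset$, and $\Phi=\Phi^{\rm odd}$ otherwise. The other series does not contribute to $\mathcal V$. Regard $\Phi$ as a power series in the coefficients of $U+\theta$. Consider its mixed derivative at $0$ with respect to the coefficients of $z^{a_1},z^{a_2},\dots$. Call the $a_i\in\frac12\mathbb Z_{\ge0}$ the *arguments*. Let $K$ be their sum and $m$ the number of integer arguments.

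Call the factors $A_k$ in a term of $\Phi$ its *vertices*. The integer arguments are distributed among the vertices. By (1), a vertex $v$ receiving $m_v$ of them contributes $\Gamma(K_v)\alpha_{K_v-m_v}$. The *sizes* $K_v\ge1$ add up to $K$.

For $\Phi^{\rm ev}$ we first rearrange the sum. Label the vertices $A_{\pm k}$ by $\pm$. The corresponding term comes from the monomial $s^{K_--m_-}s'^{K_+-m_+}$ in the integrand of (8), and $A_0$ comes from $s^{K-m}$. The integrand is symmetric. So we may keep only $A_0$ and the terms with
$$K_+-m_+\le K_--m_-,\tag{21}$$
doubling those in which the exponents of $s$ and $s'$ differ.

In both cases the one-vertex term is now
$$\tfrac12\Gamma(K)\alpha_{K-m}.\tag{22}$$
It is absent if $K<\max(1,m)$, and is halved for $\Phi^{\rm ev}$ if $K=m$. Let $\Phi'$ be the sum of the terms with at least two vertices.

Put $x_v=K_v/D$. For $r\ge1$ vertices and $K\le D$, Stirling's formula gives
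$$\Delta^{D-K}\prod_v\Gamma(K_v)\le C^r\,\Gamma(D)\,(e/3)^{(D-K)/2}\prod_vx_v^{K_v}.\tag{23}$$
Here the factor $(D/\max K_v)^{1/2}\le(r(1+D-K))^{1/2}$ has been absorbed using half of the decay $(e/3)^{D-K}$.

**Lemma 6.** *Suppose that the arguments are a subfamily of the $\ell_i$ together with $j$ arbitrary further arguments, and that $K\le D$. Then*
$$\Delta^{D-K}|\Phi'|\le C^{j+1}j!\,\frac{1+n_-}D\,\Gamma(D).$$
*If the arguments are exactly $\ell_1,\dots,\ell_n$, and $n_1$ is the number of simple zeros, then*
$$\Phi'=-\tfrac14\alpha_2n_1\Gamma(D-2)\alpha_{D-2-|\mathcal E|}+O\big((1+n_-)^3D^{-2}\Gamma(D)\big).$$

*Proof.* Fix the sizes and number them so that $K_1\ge\dots\ge K_r$. Then $x_v\le1/2$ for $v\ge2$. We first show that the terms with these sizes, multiplied by $\Delta^{D-K}/\Gamma(D)$, total at most
$$C^jj!\,(C\log D)^r\,(e/3)^{(D-K)/2}\prod_{v\ge2}x_v^{\varepsilon K_v/2}.\tag{24}$$

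*Proof of (24) for $\Phi^{\rm odd}$.* Define $\delta$ by $e^{3\delta}=2^{\varepsilon/2}$. Apply Cauchy's estimate on the circles
$$|\xi_v|=y_v=x_v^{(1-\varepsilon)/2}e^{-\delta(v-1)/r}.$$
Summed over all distributions of the integer arguments, the extracted coefficients are at most
$$\sup|C_r|\cdot\prod_vy_v^{-2K_v}\cdot\prod_i\sum_vy_v^{2a_i}.$$
We bound each factor.

- An argument $\ell_i\ge3/2$ contributes at most $\sum x_v\le1$.
- The $j$ further arguments contribute at most $r^j\le j!e^r$.
- The poles contribute at most $\exp(n_-\sum_{v\ge2}y_v)\le\prod_{v\ge2}e^{\delta K_v}$, since $n_-y_v\le D^{-\varepsilon/2}K_v$.
- We have $\prod_vx_v^{K_v}y_v^{-2K_v}\le\prod_{v\ge2}(x_v^\varepsilon e^{2\delta})^{K_v}$.
- Since $|\log(y_u/y_v)|\ge\delta|u-v|/r$, we have
$$|C_r|\le\prod_v\sum_{u\ne v}\frac{2\sqrt{y_uy_v}}{|y_u-y_v|}\le\prod_v\sum_{u\ne v}\frac{2r}{\delta|u-v|}\le r!\,(C\log D)^r.$$

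Together with (23) and $2^{\varepsilon/2}\le x_v^{-\varepsilon/2}$ for $v\ge2$, these bounds give (24).

*Proof of (24) for $\Phi^{\rm ev}$.* Here all $\ell_i\ge2$, so the vertex $+$ receives fewer than $K_+/2$ of them. Put $y=K_2/K_1$. If $K_+\le K_-$, the number of distributions is at most
$$2^j(1+y)^{K/2}y^{-K_2/2}\le2^jx_1^{-K_1/2}x_2^{-K_2/2}.$$
If $K_+>K_-$, then (21) gives $m_-\le K_--K_+/2+j$. Hence $m_-\le K_2/2+j$ and $K_1\le2K_2+2j$. The same count then applies with an extra factor $y^{-j}\le(2+2j)^j$. In both cases the coefficient $k$ of $A_kA_{-k}$ is at most $(2+2j)K_2$. Now (23) gives (24).

*Large sizes.* For fixed $k_0$ we have $\sum_{k_0\le k\le D/2}(k/D)^{\varepsilon k/2}=O(D^{-\varepsilon k_0/2})$. Put $M=K-K_1$. If $M$ is large, then either $r$ or some $K_v$ with $v\ge2$ is large. Summing (24), we find $M_0=M_0(\varepsilon)$ such that all terms with $M>M_0$ total $O(C^jj!D^{-2})$.

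The terms of $\Phi^{\rm ev}$ with $K_+>K_-$ and $M\le M_0$ have $K\le3M_0+2j$. By (24) they satisfy the same bound.

*Bounded sizes.* In the remaining terms, $M$ and $r$ are bounded. Expand the sums $\sum_v\xi_v^{2a_i}$, so that every argument is assigned to a vertex. The arguments at the vertices $v\ge2$ have sum less than $M$. For $\Phi^{\rm odd}$ this holds because $C_r=O(\xi_1^{-1})$ as $\xi_1\to\infty$. For $\Phi^{\rm ev}$ it holds because $k\ge1$. Only boundedly many coefficients of $C_r$ occur.

Suppose $a$ of the zeros and $b$ of the poles are assigned to the vertices $v\ge2$. Then $3a+b\le2M-1$. By (23), such terms total $O(C^jD^{a-M}n_-^b)$. Since $M>a$ and $n_-\le\sqrt D$, we have $D^{a-M}n_-^b\le(1+n_-)/D$. This proves the first claim.

Now let the arguments be $\ell_1,\dots,\ell_n$. A vertex of size $1$ then has the factor $\alpha_1=0$, so all sizes are at least $2$. If $b>3$ or $M-a\ge2$, then $D^{a-M}n_-^b\le(1+n_-)^3D^{-2}$.

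The only case left is $M=2$, $a=1$, $b=0$. It consists of two vertices, with one simple zero at the vertex of size $2$. Since $C_2=-4\xi_2/\xi_1+\cdots$, it contributes $\frac4{64}\cdot(-4)\,n_1\alpha_2\,\Gamma(D-2)\alpha_{D-2-|\mathcal E|}$. ∎

### 5.3. Conclusion

Expand $[t_1\cdots t_n]\Phi$ in powers of $W$. A choice of $j$ monomials of $W$ determines the remaining arguments $\ell_i$, and the defects of these monomials add up to $D-K$. So the $j$-th term is at most $\|W\|^j/j!$ times the largest value of $\Delta^{D-K}|\text{Taylor coefficient}|$.

By Lemmas 5 and 6, the terms $\Phi'$ with $j\ge1$ total $O((1+n_-)D^{-2}\Gamma(D))$. By (23), the one-vertex terms with $j\ge2$ total $O(D^{-2}\Gamma(D))$. For $j=1$ we may, with the same error, replace $W$ by $-\beta_2\sum_{\ell_i\ge2}\ell_it_iz^{\ell_i-2}$. Using (22), we obtain
$$\mathcal V=\frac{\Gamma(D)}2\alpha_{D-|\mathcal E|}-\frac{\Gamma(D-2)}2\alpha_{D-2-|\mathcal E|}\Big(\frac{\alpha_2}2n_1+\beta_2\sum_{\ell_i\ge2}\ell_i\Big)+O\Big(\frac{(1+n_-)^3}{D^2}\Gamma(D)\Big).$$

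The number $D-|\mathcal E|=2g-2+|\mathcal O|$ is even and at least $D/2$. So both values of $\alpha$ with large index equal $4/\pi$ up to an exponentially small error. Since $\beta_2=\pi^2/24$ and $\alpha_2/2=\frac32\beta_2$, the bracket equals $\frac{\pi^2}{24}(D-n_-/2)$. Therefore
$$\mathcal V(\mathbf d)=\frac2\pi\,\Gamma(D)\Big(1-\frac{\pi^2}{24D}+O\Big(\frac{(1+n_-)^3}{D^2}\Big)\Big).$$
Since $4^D=\prod_i2^{d_i+2}$, this is Theorem 1. ∎
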